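\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\allowdisplaybreaks[3]

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ud}{\mathrm{\,d}}
\newcommand{\eee}{\mathrm e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\overline{\mathfrak m}}
\newcommand{\fh}{\mathfrak h}

\title[Kink clusters with radiation]{Dynamics of kink clusters with radiation \\ for scalar fields in dimension 1+1}
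\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a real scalar field in dimension $1+1$ with an even double-well potential, whose kink has neither internal modes nor a threshold resonance. Jendrej and Lawrie determined the motion of kink clusters, which are chains of kinks and antikinks sharing one asymptotic velocity, when no radiation is present. Here we allow radiation.

For a chain of any number of distant slow kinks with a small localised perturbation, we prove the following alternative. Either two kinks collide, or the chain splits into clusters, the radiation decays like $t^{-1/2}$, and the distances inside each cluster obey the same logarithmic law, with the same constants, as in the absence of radiation. Conversely, for any such positions and perturbation, every small non-decreasing list of asymptotic velocities is attained for some choice of the initial velocities. The proofs combine an energy for the Lorentz boost of the radiation with an observability estimate which remains valid when the kinks separate only logarithmically.
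\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
We consider the equation
\begin{equation}\label{eq:main}
\partial_t^2\phi-\partial_x^2\phi+U'(\phi)=0,\qquad (t,x)\in\bR\times\bR,\quad \phi(t,x)\in\bR.
\end{equation}
The potential $U:\bR\to[0,\infty)$ is smooth, even and positive on $(-1,1)$, with $U(\pm1)=0$ and $U''(\pm1)=1$. We write $\bs\phi=(\phi,\partial_t\phi)$ and denote the conserved energy by
\[
E(\bs\phi)=\int\Big(\frac12\phi_t^2+\frac12\phi_x^2+U(\phi)\Big)\ud x .
\]
The \emph{kink} $H$ is the odd increasing static solution joining $-1$ to $1$. Its energy is $M:=\|H'\|_{L^2}^2$, and $H(x)=1-\kappa\eee^{-x}+O(\eee^{-2x})$ as $x\to\infty$, for some $\kappa>0$. With $\gamma_v:=(1-v^2)^{-1/2}$, moving kinks and multi-kink configurations are given by
\begin{gather*}
\bs H(a,v):=\big(H(\gamma_v(x-a)),\,-v\gamma_vH'(\gamma_v(x-a))\big),\\
\bs H(\vec a,\vec v):=\bs1+\sum_{k=1}^n(-1)^k\big(\bs H(a_k,v_k)+\bs1\big),\qquad \bs1:=(1,0).
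\end{gather*}

Jendrej and Lawrie \cite{JL1} studied \emph{kink clusters}: solutions which approach $\bs H(\vec a(t),0)$ in the energy norm as $t\to\infty$, with $a_{k+1}-a_k\to\infty$. They proved that every such solution satisfies
\begin{equation}\label{eq:JL}
a_{k+1}(t)-a_k(t)=2\log(\kappa t)-\log\frac{Mk(n-k)}2+o(1),
\end{equation}
and that the initial positions can be prescribed. These solutions have energy exactly $nM$ and form an $n$-dimensional family \cite{JL2}. What happens in the presence of radiation was left open in \cite{JL1}.

The difficulty is that the forces producing \eqref{eq:JL} are only of size $t^{-2}$. Radiation keeps a fixed amount of energy, and its energy density is of size $t^{-1}$. It is partly trapped between neighbouring kinks, whose distance grows only like $\log t$, and its self-interaction is long range. The purpose of this paper is to show that \eqref{eq:JL} nevertheless survives, under the following condition on $\cL:=-\partial_x^2+U''(H)$.
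\begin{enumerate}[(S)]
\item For $0<\omega^2\le1$, the equation $\cL f=\omega^2f$ has no non-zero bounded solution.
\end{enumerate}
In other words, there is no internal mode and no threshold resonance. We assume nothing further about the nonlinearity. In particular, it may be quadratic at the vacua, and the cubic term may have either sign.

\subsection{Main results}
Let $\cE:=H^1\times L^2$ and $\Omega(\bs f,\bs g):=\int(f\dot g-\dot fg)\ud x$. A state close to a chain of distant slow kinks has a locally unique decomposition
\begin{equation}\label{eq:decomp}
\bs\phi=\bs H(\vec a,\vec v)+\bs g,\qquad \Omega\big(\bs g,\partial_a\bs H(a_k,v_k)\big)=\Omega\big(\bs g,\partial_v\bs H(a_k,v_k)\big)=0\quad\text{for all }k.
\end{equation}
This follows from the implicit function theorem, since $\Omega(\partial_a\bs H,\partial_v\bs H)=M\gamma_v^3$; see \cite{JL2}. We call $\bs g=(g,\dot g)$ the \emph{radiation}, and set
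\[
\gamma_k:=\gamma_{v_k},\qquad y_k:=\gamma_k(a_{k+1}-a_k),\qquad y_0=y_n:=\infty,\qquad \rho:=\sum_{k=1}^{n-1}\eee^{-y_k}.
\]
Given large numbers $N$ and $L$, we consider initial data $\bs\phi(0)=\bs H(\vec a_0,\vec v_0)+\bs g_0$ such that
\begin{gather}
|a_{0,k}|\le L,\qquad a_{0,k+1}-a_{0,k}\ge3N\log L,\qquad \|\la x\ra\bs g_0\|_{H^2\times H^1}\le L^{-2N},\label{eq:data}\\
|v_{0,k}|\le L^{3-N}.\label{eq:datav}
\end{gather}

\begin{mainthm}\label{thm:1}
Assume \textup{(S)} and let $n\ge2$. There exist $N,\sigma,\eta_0>0$ such that, for all $\eta\in(0,\eta_0]$ and $L\ge L_0(\eta)$, any solution with data satisfying \eqref{eq:data} and \eqref{eq:datav} behaves in one of the following two ways.
\begin{enumerate}[(i)]
\item \textup{(Collision.)} There is $T<\infty$ such that \eqref{eq:decomp} holds on $[0,T]$ with $\|\bs g\|_\cE\le\eta^{1/4}$, and $\rho(T)=\eta$.
\item \textup{(Expansion.)} The decomposition \eqref{eq:decomp} holds for all $t\ge0$, with $\rho<\eta$, and the velocities $v_k(t)$ converge to limits $w_1\le\dots\le w_n$. As $t\to\infty$,
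\begin{gather}
\|g(t)\|_{L^\infty}=O(t^{-1/2}),\qquad \int_t^\infty\sum_k\|\bs g(t')\|^2_{\cE(|x-a_k(t')|\le1)}\ud t'=O(t^{-1-\sigma}),\label{eq:thm-rad}\\
\tfrac12\|\bs g(t)\|_\cE^2\to E(\bs\phi)-M\sum_k\gamma_{w_k}.\label{eq:thm-en}
\end{gather}
If $w_{i+1}=\dots=w_{i+\nu}=w$ is a maximal group of equal limits and $\Gamma:=\gamma_w$, then
\begin{align}
\Gamma\big(a_{i+k+1}(t)-a_{i+k}(t)\big)&=2\log\frac{\kappa t}\Gamma-\log\frac{Mk(\nu-k)}2+o(1),&&1\le k<\nu,\label{eq:law}\\
\Gamma t\big(v_{i+k}(t)-w\big)&=2k-\nu-1+o(1),&&1\le k\le\nu,\label{eq:lawv}
\end{align}
and $\frac1\nu\sum_{k=1}^\nu a_{i+k}(t)-wt$ has a finite limit.
\end{enumerate}
\end{mainthm}

Formula \eqref{eq:law} is \eqref{eq:JL} written in the rest frame of the cluster. Thus a group of kinks which neither collides nor separates linearly has a single possible asymptotic shape, and this shape does not depend on the radiation.

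The second result shows that every cluster structure occurs, for any admissible positions and perturbation.

\begin{mainthm}\label{thm:2}
In the setting of Theorem~\ref{thm:1}, let $\vec a_0$ and $\bs g_0$ satisfy \eqref{eq:data}, and let $w_1\le\dots\le w_n$ with $|w_k|\le L^{2-N}$. Then there exists $\vec v_0$ satisfying \eqref{eq:datav} for which alternative \textup{(ii)} holds with the asymptotic velocities $w_1,\dots,w_n$. In particular, taking $\vec w=0$ gives a solution which satisfies \eqref{eq:JL}.
\end{mainthm}

\begin{remark}
If the initial distances are comparable to $L$, the interaction is exponentially small in $L$, whereas $\bs g_0$ is only required to be polynomially small. For example, take $\bs g_0=(0,\dot g_0)$, with $\dot g_0$ a bump supported in $[2L,2L+1]$ and $\|\dot g_0\|_{L^2}=L^{-3N}$. Then $E(\bs\phi)>nM$. By \eqref{eq:thm-en}, the cluster with $\vec w=0$ then carries a positive amount of radiation for all time.
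\end{remark}

\begin{remark}
Condition (S) holds if $P:=(U')^2/U-U''>1$ on $(-1,1)$. Indeed, if $\cL f=\omega^2f$, then $h:=f'-(H''/H')f$ solves $h''=(P(H)-\omega^2)h$. For $f$ bounded and $\omega^2\le1$, the function $h^2$ is convex and bounded. Hence $h=0$, so $f$ is a multiple of $H'$. This Darboux transformation is used in \cite{KMMV}.

The \emph{double sine-Gordon} potentials $U=\pi^{-2}(u+\epsilon u^2)$, where $u=1+\cos\pi\phi$, satisfy (S) for every $\epsilon>0$, because
\[
P=1+\epsilon u^2+\frac{(2-u)\epsilon^2u^2}{1+\epsilon u}.
\]
\end{remark}

\begin{remark}
The $\phi^4$ and sine-Gordon models do not satisfy (S) and are not covered. We do not prove that $\vec v_0$ in Theorem~\ref{thm:2} is unique, and we do not follow the solution beyond a collision.
\end{remark}

\subsection{Structure of the paper and main ideas}
Section~\ref{sec:lin} contains two estimates for static Schr\"odinger operators. In Section~\ref{sec:mod} we set up a bootstrap and derive the attractive Toda system of \cite{JL1}, with an additional force bounded by the local energy of the radiation. The kinks of a cluster have relative momenta of size $1/t$. We therefore need the total impulse of this force after time $t$ to be $o(1/t)$, which is the second bound in \eqref{eq:thm-rad}.

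The radiation is studied in Section~\ref{sec:rad}, through its Lorentz boost $z=tg_x+x\dot g$. The boost does not commute with the potentials created by the kinks, and the commutators contribute $t^2$ times the local energy to the energy identity for $z$. We cancel these terms exactly, by adding to the energy one local quadratic form per kink. Condition (S) makes the corrected energy coercive. The remaining errors are smaller by almost a factor of $t$, which just fails to make them integrable.

The missing power of $t$ comes from an observability estimate. On average in time, the radiation near a group of kinks is controlled by the \emph{mean} of $|z/t|^2$ over a much larger interval. This argument uses no dispersive estimate for operators with several potentials, and it does not require the kinks to move apart. The sharp decay $t^{-1/2}$ follows from conservation of energy in thin cones, and the quadratic terms are removed by a normal form.

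Section~\ref{sec:asym} closes the bootstrap and proves Theorem~\ref{thm:1}. The proof of \eqref{eq:JL} in \cite{JL1} uses the equality $E=nM$, which is no longer available, and we replace it by a short convexity argument. Theorem~\ref{thm:2} is proved in Section~\ref{sec:exist} by a degree argument.

\subsection{Other related results}
The closest works are \cite{JL1,JL2} and, for $n=2$, \cite{JKL}. From \cite{JL1} we take the interaction force, the monotone quantity used in Lemma~\ref{lem:collapse}, and the idea of a topological shooting argument. Multi-kinks with distinct velocities and no radiation were constructed in \cite{CJ}. Slow kink-kink collisions in the $\phi^6$ model were studied by Moutinho \cite{Mou}. For the asymptotic stability of a single kink, see \cite{KK,KMMV,GP,CLY}. Asymptotic stability of multi-solitons with distinct velocities was proved in \cite{CJ3} for Klein-Gordon equations in dimension three. The main point of the present paper is the case of equal velocities. Theorem~\ref{thm:1} is a field-theoretic analogue of the description of final evolutions in the $n$-body problem by Marchal and Saari \cite{MS}.

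The boost vector field is due to Klainerman \cite{Kl} and the normal form to Shatah \cite{Sh}. A vector field adapted to a fixed potential appears in \cite{CGV}, and energies with a multiplier depending on $x/t$ appear in \cite{MM}. Our pointwise estimate is a variant of the analysis along rays of \cite{De,LS,IT}. Lemma~\ref{lem:obs} is in the spirit of one-dimensional resolvent bounds such as \cite{DS}.

\subsection{Notation}
For a pair $\bs f=(f,\dot f)$, we set
\[
|\bs f|_1^2:=f^2+f_x^2+\dot f^2,\qquad |\bs f|_2^2:=|\bs f|_1^2+f_{xx}^2+\dot f_x^2,\qquad \bs A\bs f:=(\dot f,f_{xx}-f).
\]
An unlabelled norm is that of $\cE$ for pairs and that of $L^2$ for functions. The polarisation of a quadratic form $Q$ is written $Q(\cdot,\cdot)$. We let $V_0:=U''(H)-1$ and fix
\[
J:=200n+130,\qquad \sigma:=\frac{(2J)^{-n}}{100},\qquad\theta:=\frac\sigma{100},\qquad\epsilon:=\frac\theta{100},\qquad N:=\frac1\theta .
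\]
Implicit constants depend only on $U$ and $n$. We choose first $\eta$ small and then $L$ large. The weighted regularity in \eqref{eq:data} is propagated by the flow, and the differential identities below are justified in the usual way, by approximation with smoother data.

\section{The linearised operator}\label{sec:lin}
\subsection{A Hardy inequality}
\begin{lemma}\label{lem:hardy}
There exist $c,C,R_0>0$ such that, for every interval $I\supset[-R_0,R_0]$ and $f\in H^1(I)$,
\[
\int_I\big(|f'|^2+V_0|f|^2\big)\ge c\Big(\int_I|f'|^2+|f(0)|^2\Big)-C\Big|\int_IfH'\Big|^2 .
\]
\end{lemma}
\begin{proof}
First let $I=\bR$, and work in the Hilbert space with norm $(\int|f'|^2+|f(0)|^2)^{1/2}$. In this space $C_c^\infty$ is dense, and the left hand side $q(f)$ is a compact perturbation of the squared norm. By (S) and the spectral theorem, $q\ge0$ on $\{\int fH'=0\}$.

If $q$ were not coercive on this subspace, it would vanish at some $f\neq0$, and then $(\cL-1)f=c'H'$. Pairing with $H'$ gives $c'=0$. Solutions of $(\cL-1)f=0$ are asymptotically affine and $f'\in L^2$, so $f$ is bounded, contrary to (S). This proves the case $I=\bR$.

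In general, extend $f$ by constants. Since $|f(y)|^2\lesssim\la y\ra(\int_I|f'|^2+|f(0)|^2)$, the contribution of $\bR\setminus I$ is absorbed if $R_0$ is large.
\end{proof}

\subsection{Observability for several potentials}
\begin{lemma}\label{lem:obs}
There exist $\eta_1,D_0,\ell_0>0$ with the following property. Let $\ell\ge\ell_0$ and $R:=\ell^J$. Let $x_1,\dots,x_\nu\in[-\ell,\ell]$, $1\le\nu\le n$, have mutual distances at least $D_0$, and put $V^\sharp:=\sum_jV_0(\cdot-x_j)$. Suppose that $-1\le\mu\le\ell^5$ and
\[
-u''+(V^\sharp-\mu)u=f\qquad\text{on }(-R,R).
\]
Let $\delta\ge0$. If $\mu\le1$, suppose in addition that, for all $j$,
\begin{equation}\label{eq:defect}
\Big|\int_{-R}^Ru\,H'(\cdot-x_j)\Big|\le\delta+\eta_1\int_{-R}^R\eee^{-|y-x_j|/2}\big(|u|+|u'|\big)\ud y.
\end{equation}
Then
\[
\|u\|_{H^1(-\ell,\ell)}\lesssim\ell^{-10}\|u'\|_{L^2(-R,R)}+R^2\big(\|f\|_{L^2(-R,R)}+\delta\big).
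\]
\end{lemma}
\begin{proof}
Put $A:=\|u'\|_{L^2(-R,R)}$. Let $I_j$ be the set of points for which $x_j$ is the nearest centre. For a real cutoff $\chi$ vanishing at $\pm R$,
\begin{equation}\label{eq:ims}
\int\big(|(\chi u)'|^2+V^\sharp|\chi u|^2\big)=\mu\|\chi u\|^2+\|\chi'u\|^2+\operatorname{Re}\int f\chi^2\bar u .
\end{equation}

\textbf{Case 1:} $\mu\ge\ell^{-100}$. On $I_j$ we have $|V^\sharp|\lesssim\eee^{-|y-x_j|}$. Consider a solution of the homogeneous equation with data of size one at $x_j$. The Volterra equation with kernel $\sin(\sqrt\mu(y-y'))/\sqrt\mu$ and Gronwall's inequality show that it is $O(\la y-x_j\ra)$ on $I_j$. Inserting this bound back shows that the solution and its derivative are $O(\mu^{1/2}+\mu^{-1/2})=O(\ell^{50})$.

Transfer matrices have determinant one. Hence the transfer matrix between any two points has norm $\lesssim B:=\ell^{100n}$. For every $y\in(-R,R)$ we obtain
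\[
S:=\sup_{(-R,R)}(|u|+|u'|)\lesssim B\big(|u(y)|+|u'(y)|+R^{1/2}\|f\|\big).
\]
Take $\chi$ supported in $[R/2,R]$ and equal to $1$ on the middle half of that interval. Then \eqref{eq:ims} gives $\mu\|\chi u\|^2\lesssim A^2+S^2/R+R^{1/2}S\|f\|$. We average the bound for $S^2$ over the middle half and use $B^2\ell^{100}/R=\ell^{-30}$. This yields $S\lesssim\ell^{-15}A+R\|f\|$, which suffices.

In the other two cases we take $\chi=1$ on $[-2\ell,2\ell]$ and set $X^2:=\|(\chi u)'\|^2+\sum_j|u(x_j)|^2$. We have $|u(y)|\lesssim X+\la y-x_1\ra^{1/2}A$ and $\|u\|_{H^1(-\ell,\ell)}\lesssim\ell X$. Apply Lemma~\ref{lem:hardy} on each $I_j$ and use \eqref{eq:defect}. For $D_0$ large and $\eta_1$ small, the left hand side of \eqref{eq:ims} is at least
\[
cX^2-C\delta^2-C\eee^{-\ell/4}A^2.
\]

\textbf{Case 2:} $\mu\le-\ell^{-100}$. Let $\chi$ be the product of $\exp(-\frac12\sqrt{|\mu|}(|y|-2\ell)_+)$ and a cutoff equal to $1$ on $[-R/2,R/2]$. Then $(\chi')^2\le|\mu|\chi^2+\eee^{-\ell}$ and $\|\chi u\|\lesssim RX$. Therefore $X\lesssim\ell^{-14}A+R\|f\|+\delta$.

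\textbf{Case 3:} $|\mu|\le\ell^{-100}$. Let $\chi$ equal $1$ on $[-\ell^2,\ell^2]$ and be supported in $[-2\ell^2,2\ell^2]$. On each component of $\{2\ell\le|y|\le\ell^{30}\}$, the mean of $u'$ is $O(\ell^{-15}A)$. By the equation, its oscillation there is $O(\ell^{-55}(X+A)+\ell^{15}\|f\|)$. Thus on this set
\[
|u'|\lesssim K:=\ell^{-15}A+\ell^{-55}X+\ell^{15}\|f\|.
\]
It follows that $|u|\lesssim\ell^{1/2}X+\ell^2K$ on the support of $\chi$, so $\|\chi'u\|^2\lesssim\ell^{-1}X^2+\ell^2K^2$. Also $\|\chi u\|\lesssim\ell^2X$. Now \eqref{eq:ims} gives $X\lesssim\ell^{-14}A+\ell^{16}\|f\|+\delta$.
\end{proof}

\section{Estimates on the modulation parameters}\label{sec:mod}
\subsection{The bootstrap}
We translate time so that the data are given at $t_0:=L^N$. This does not affect the asymptotic statements. After a change of the parameters by $O(t_0^{-2})$, the conditions \eqref{eq:decomp} hold at $t_0$, and
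\begin{equation}\label{eq:init}
|v_k|\lesssim t_0^{-1+3\theta},\qquad|a_k-t_0v_k|\lesssim t_0^{3\theta},\qquad\rho\lesssim t_0^{-3},\qquad\|\la x\ra\bs g\|_{H^2\times H^1}\lesssim t_0^{-2+\theta}.
\end{equation}
Let $\Phi$ and $H_k$ be the first components of $\bs H(\vec a,\vec v)$ and $\bs H_k:=\bs H(a_k,v_k)$. We write
\[
G:=U'(\Phi+g)-U'(\Phi)-U''(\Phi)g,\qquad V:=U''(\Phi)-1,\qquad V_k:=U''(H_k)-1.
\]
We regard $G$ as a function of $(\Phi,g)$, and let $W$ be its primitive in $g$ vanishing at $g=0$. The \emph{boost of the radiation} is
\[
\bs z=(z,\dot z):=\bs Z\bs g-(0,xG),\qquad \bs Z\bs f:=\big(tf_x+x\dot f,\ f_x+t\dot f_x+x(f_{xx}-f)\big).
\]
With $d(t,x):=\min_k|x-a_k(t)|$, we define a weight, two local norms and a scale:
\[
\varpi:=\la d\ra^{-20},\qquad\fm:=\big\|\la d\ra^{-3}|\bs g|_1\big\|,\qquad\fM:=\big\|\la d\ra^{-3}|\bs g|_2\big\|,\qquad\lambda:=\max\big(t^{-1+\theta},\sqrt\rho\big).
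\]
In the rest of this section and in Section~\ref{sec:rad}, we assume that on an interval $[t_0,T]$ we have $\rho\le\eta$ and
\begin{equation}\label{eq:B}
\begin{gathered}
|v_k|\le\eta^{1/3},\qquad|v_k-a_k/t|\le\lambda^{1-3\theta},\qquad\|\bs g\|\le\eta^{1/4},\qquad\|\partial_x\bs g\|\le t^\theta,\\
\|\bs z\|/t+\fM\le\lambda^{1+\theta/2}.
\end{gathered}
\end{equation}
These bounds hold strictly at $t_0$. They imply $|a_k|\le\eta^{1/4}t$. Note also that $1/t\le\lambda^{1+\theta/2}$ and $\lambda\le\eta^{1/2}$.

\subsection{Modulation equations}
\begin{lemma}\label{lem:mod}
We have
\begin{equation}\label{eq:g}
\partial_t\bs g=\bs A\bs g-(0,Vg+G)+\bs r,
\end{equation}
where $\bs r=(r,\dot r)$ and $V-\sum_kV_k$, together with their first four derivatives in $x$, are $O(\lambda^{2-\theta}\varpi)$. Moreover,
\begin{gather}
|a_k'-v_k|+|v_k'|\lesssim\lambda^2,\label{eq:av}\\
M\gamma_k^3v_k'=2\kappa^2\big(\eee^{-y_k}-\eee^{-y_{k-1}}\big)+O(\lambda^{5/2}+\fm^2).\label{eq:force}
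\end{gather}
\end{lemma}
\begin{proof}
Let $i<j$. If $a_j-a_i\le10\log(1/\lambda)$, then $|\gamma_i-\gamma_j|\lesssim\lambda^{1-4\theta}$ by \eqref{eq:B}. Otherwise $\eee^{-(a_j-a_i)}\le\lambda^{10}$. In both cases,
\begin{equation}\label{eq:pq}
|1-H_i|\,|1+H_j|\lesssim\min\big(\lambda^2,\lambda^{2-\theta}\varpi\big).
\end{equation}
Both $V-\sum V_k$ and $\mathcal I:=U'(\Phi)-\sum(-1)^kU'(H_k)$ are bounded by a sum of such products, and so are their derivatives; compare \cite[Lemma 2.6]{JL1}. Equation \eqref{eq:g} holds with
\[
\bs r=-\sum_k(-1)^k\big((a_k'-v_k)\partial_a\bs H_k+v_k'\partial_v\bs H_k\big)-(0,\mathcal I).
\]

We now differentiate the orthogonality conditions. The flow linearised at a single moving kink preserves the span of $\partial_a\bs H_k$ and $\partial_v\bs H_k$. Hence the terms linear in $\bs g$ cancel, up to $O(\lambda^{2-\theta}\fm)$, which comes from $V-V_k$, and up to $O(\fm)$ times $|a_k'-v_k|+|v_k'|$. The term $G$ contributes $O(\fm^2)$. The matrix of the resulting system is diagonal, with entries $\pm M\gamma_k^3$, up to $O(\lambda)$. This gives \eqref{eq:av}, hence the bound on $\bs r$, and
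\[
M\gamma_k^3v_k'=(-1)^k\int\partial_xH_k\,\mathcal I\ud x+O(\lambda^{5/2}+\fm^2).
\]
By the first sentences of the proof, replacing every $\gamma_j$ by $\gamma_k$ changes the integral by $O(\lambda^{5/2})$. After this replacement, a change of variable turns it into the force in a static configuration. By \cite[Lemma 2.4]{JL1}, that force equals $2\kappa^2(\eee^{-y_k}-\eee^{-y_{k-1}})+O(y_{\min}\eee^{-2y_{\min}})$, where the $y_j$ are the static distances. This proves \eqref{eq:force}.
\end{proof}

Let $q_k:=\gamma_k(v_{k+1}-v_k)$. From \eqref{eq:B} and \eqref{eq:av},
\begin{equation}\label{eq:yq}
y_k'=q_k+O\big(\lambda^2(1+y_k)\big),\qquad|q_k|\lesssim\lambda^{1-3\theta}(1+y_k),\qquad|\rho'|\lesssim\lambda^{3-4\theta}.
\end{equation}
In particular, $\lambda$ is constant up to a factor $2$ on time intervals of length $3\lambda^{-1/2}$.

\subsection{Collapse}
We write $\Delta$ for the discrete Dirichlet Laplacian, $(\Delta\vec x)_k=2x_k-x_{k-1}-x_{k+1}$. It is positive definite.

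\begin{lemma}\label{lem:collapse}
Suppose that $T_1\le T$ is the first time at which $\rho=t^{-2+2\theta}$. Then, for $t\in[T_1,T]$ and any fixed $\beta>1$,
\[
t-T_1\lesssim T_1^{1-\theta},\qquad\rho(t)\ge\tfrac12t^{-2+2\theta},\qquad\int_{T_1}^t\lambda^\beta\lesssim_\beta\lambda(t)^{\beta-1}.
\]
\end{lemma}
\begin{proof}
Here $o(1)$ denotes a quantity which is small when $\eta$ is small and $L$ is large. As long as $\rho\ge\frac12t^{-2+2\theta}$, we have $\lambda^2\simeq\rho$ and $\fm^2=o(\rho)$. Let $u:=-\sum q_k\eee^{-y_k}$. By \eqref{eq:force} and \eqref{eq:yq},
\[
\rho'=u+o(\rho^{3/2}),\qquad u'=\sum_kq_k^2\eee^{-y_k}+\frac{2\kappa^2}M\,\eee^{-\vec y}\cdot\Delta\eee^{-\vec y}+o(\rho^2)\ge c\rho^2 .
\]
Put $X:=u\rho^{-3/2}$ and $s:=\int_{T_1}^t\sqrt\rho$. Then
\[
\frac{\mathrm d\log\rho}{\mathrm ds}=X+o(1),\qquad\frac{\mathrm dX}{\mathrm ds}\ge c-\frac32X\big(X+o(1)\big).
\]
At $T_1$ we have $\rho'\ge-2\rho/T_1$, so $X\ge-o(1)$. Hence $X\ge\min(c_1,cs/2-o(1))$ for some $c_1>0$. Consequently $\rho\ge(1-o(1))\rho(T_1)$, and $\rho(s)\gtrsim\eee^{c_1(s-s')/2}\rho(s')$ for $s\ge s'\ge0$. All the claims follow, using $\mathrm dt=\rho^{-1/2}\,\mathrm ds$.
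\end{proof}

\section{Estimates on the radiation}\label{sec:rad}
\subsection{Consequences of the bound on the boost}
Let $s:=x/t$, and set $e_1:=z/t$, $e_2:=(z_x-\dot g)/t$ and $e_3:=(\dot z-g_x)/t$. By \eqref{eq:B}, the vector $e=(e_1,e_2,e_3)$ satisfies $\|e\|+\|e_1\|_{L^\infty}\lesssim\lambda^{1+\theta/2}$. The definition of $\bs z$ gives
\begin{equation}\label{eq:e}
\begin{gathered}
g_x+s\dot g=e_1,\qquad\dot g_x+s(g_{xx}-g-G)=e_3,\\
(1-s^2)g_{xx}+s^2(g+G)=e_2-se_3,\qquad(1-s^2)\dot g_x-s(g+G)=e_3-se_2.
\end{gathered}
\end{equation}
For $|s|\le1$, define $p\ge0$ by
\[
p^2:=g^2+2W+(1-s^2)\dot g^2\simeq g^2+(1-s^2)\dot g^2 .
\]
For $|s|\ge\frac12$, let $c(s):=s^{-2}-1$, $e_0:=(e_2-se_3)/s^2$ and $\Pi:=cg_x^2+g^2+2W$. Then $cg_{xx}+g+G=e_0$, and \eqref{eq:e} yields
\begin{align}
\tfrac12(p^2)_x&=(g+G)e_1+\dot g(e_3-se_2)-s\dot g^2/t+W_\Phi\Phi_x,\label{eq:px}\\
\Pi_x&=2g_xe_0+c_xg_x^2+2W_\Phi\Phi_x.\label{eq:Pix}
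\end{align}
Here $|c_x|\lesssim1/t$ and $|W_\Phi|\lesssim|g|^3$. If $\frac12\le s_1<1$, then
\begin{equation}\label{eq:gPi}
\sup_{|s|\ge s_1}g^2\lesssim\sup_{|s|\ge s_1}|\Pi|,
\end{equation}
because at a maximum of $|g|$ we have either $g_x=0$, or $|s|=s_1$ and $c>0$.

With an inhomogeneous Littlewood-Paley decomposition $(P_\Lambda)_{\Lambda\ge1}$, we set
\[
\fh(\bs f):=\sup_\Lambda\Lambda^\epsilon\big(\|P_\Lambda f\|_{L^\infty}+\Lambda^{-1}\|P_\Lambda\dot f\|_{L^\infty}\big),\qquad\fh:=\fh(\bs g).
\]

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item For $|x|,|x'|\le t/2$,
\[
p(x)\lesssim p(x')+|x-x'|^{1/2}\|\bs z\|/t,\qquad|\bs g|_2\lesssim p+|\bs z|_1/t.
\]
In particular, $\fM\lesssim\sum_kp(a_k)+\|\bs z\|/t+t^{-2}$. For $1\le R\le t/8$, the $H^2\times H^1$ norm of $\bs g$ on $\{|x-a_k|\le R\}$ is $O(R\lambda)$.
\item We have $\sup_{|s|\le1}p^2+\|g\|_{L^\infty}^2\lesssim\lambda^{1+\theta/2}$ and $\fh^2\lesssim\lambda^{1+\theta/3}$.
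\end{enumerate}
\end{lemma}
\begin{proof}
For $|s|\le\frac12$, the relations \eqref{eq:e} give the bound on $|\bs g|_2$, and \eqref{eq:px} gives
\[
|p_x|\lesssim|\bs z|_1/t+(1/t+|\Phi_x|)p.
\]
Gronwall's inequality proves (i). The region $|x|\ge t/2$ contributes $O(t^{-3+\theta})$ to $\fM$, and $p(a_k)\lesssim\fM$.

For (ii), integrate \eqref{eq:px} from $a_1$ and \eqref{eq:Pix} from $\pm\infty$, and use \eqref{eq:gPi}. This gives the first bound. Next, let $\chi$ equal $1$ on $[-\frac14,\frac14]$ and be supported in $[-\frac12,\frac12]$. Then
\begin{equation}\label{eq:gdot}
\dot g=\chi(s)\dot g+\frac{1-\chi(s)}s\,(e_1-g_x).
\end{equation}
Hence $\|P_\Lambda g\|_{L^\infty}+\Lambda^{-1}\|P_\Lambda\dot g\|_{L^\infty}\lesssim\lambda^{1/2+\theta/4}$. By Bernstein's inequality the same quantity is $O(\Lambda^{-1/2})$, and interpolation gives the bound on $\fh$.
\end{proof}

\subsection{Local decay}
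The next result improves the bound $\fm\le\lambda$ by the factor $\lambda^\sigma$, on average in time. It is essential that $\sigma$ is much larger than $\theta$.

\begin{proposition}\label{prop:local}
Let $\lambda=\lambda(t_1)$ and $\tau:=\lambda^{-1/2}$, and suppose that $[t_1-\tau,t_1+2\tau]\subset[t_0,T]$. Then
\[
\int_{t_1}^{t_1+\tau}\fm^2\ud t\lesssim\tau\lambda^{2+2\sigma}.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1.} (Freezing a group of kinks.) Fix $k$. For $1\le i\le n$, let $\ell_i:=\lambda^{-(2J)^{-i}/100}$. The intervals $[\ell_i/2,4\ell_i^J]$ are disjoint. So for some $\ell=\ell_i$, no distance $|a_j(t_1)-a_k(t_1)|$ belongs to $[\ell/2,4R]$, where $R:=\ell^J$. Note that $\lambda^{-\sigma}\le\ell\le R\le\lambda^{-1/200}$.

Put $v:=v_k(t_1)$, $\gamma:=\gamma_v$ and
\[
y:=\gamma\big(x-a_k(t_1)-v(t-t_1)\big).
\]
Let $x_j$ be the $y$-coordinates, at time $t_1$, of the kinks within distance $\ell/2$ of $a_k(t_1)$, and define $V^\sharp(y)$ as in Lemma~\ref{lem:obs}. By \eqref{eq:B} and \eqref{eq:av}, during the interval $[t_1-\tau,t_1+2\tau]$ these kinks have velocities $v+O(\ell\lambda^{1-3\theta})$. They therefore move by $O(\ell\lambda^{1/2-3\theta})$ in the variable $y$. All the other kinks stay in $|y|\ge3R$.

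Let $\chi(t)$ be supported in that time interval, equal to $1$ on $[t_1,t_1+\tau]$, with $|\chi'|\lesssim\lambda^{1/2}$. Set $(h,\dot h):=\chi\bs g$ and $D:=\partial_t-\gamma v\partial_y$. By Lemmas~\ref{lem:mod} and~\ref{lem:basic}(i), on $|y|\le R$ we have
\[
Dh=\dot h+f_1,\qquad D\dot h=\gamma^2h_{yy}-h-V^\sharp h+f_2,\qquad\|f_1\|_{H^1}+\|f_2\|_{L^2}\lesssim\lambda^{7/5}.
\]
The conditions $\Omega(\bs g,\partial_v\bs H_j)=0$ also hold up to $O(\lambda^{7/5})$ if we replace $\bs H_j$ by its frozen version and integrate only over $|y|\le R$. Finally, $g_x+v\dot g=e_1+(v-s)\dot g$, so
\begin{equation}\label{eq:normal}
\|\gamma h_y+v\dot h\|_{L^2(|y|\le R)}\lesssim\lambda .
\end{equation}

\textbf{Step 2.} (Fourier transform in time.) Decompose $h$ into modes $\eee^{-i\omega t}\wh h(\omega,y)$. The derivative $\partial_t(h,h_y,\dot h)$ is $O(\ell\lambda)$ in $L^2(|y|\le\ell)$. Hence the frequencies $|\omega|\ge\ell^2$ contribute $O(\tau\ell^{-2}\lambda^2)$ to $\int\|(h,\dot h)\|^2_{\cE(|y|\le\ell)}\ud t$.

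For $|\omega|\le\ell^2$, let $u:=\eee^{-i\gamma v\omega y}\,\wh h$. A direct computation gives
\[
-u''+(V^\sharp-\mu)u=\eee^{-i\gamma v\omega y}\big(\wh{f_2}+\wh{Df_1}\big),\qquad\mu:=\gamma^2\omega^2-1,
\]
and
\[
u'=\gamma\,\eee^{-i\gamma v\omega y}\big(\gamma\wh h_y+v\wh{\dot h}+v\wh{f_1}\big).
\]
The frozen vector $\partial_v\bs H_j$ equals $(0,-H'(y-x_j))+O(|v|\la y-x_j\ra\eee^{-|y-x_j|})$. If $\mu\le1$, then $|\omega|\le2$. Since $|v|\le\eta^{1/3}$, the orthogonality conditions then imply \eqref{eq:defect}, with $\|\delta\|_{L^2_\omega}^2\lesssim\tau\lambda^{14/5}$.

We apply Lemma~\ref{lem:obs} for each $\omega$. Returning from $u$ to $(h,\dot h)$ costs a factor $\ell^2$. Plancherel's theorem and \eqref{eq:normal} give
\[
\int_{t_1}^{t_1+\tau}\|\bs g\|^2_{\cE(|x-a_k|\le\ell/4)}\ud t\lesssim\tau\big(\ell^{-2}\lambda^2+\lambda^{5/2}\big)\lesssim\tau\lambda^{2+2\sigma}.
\]
We sum over $k$. By Lemma~\ref{lem:basic}(i), the region $d\ge\lambda^{-\sigma}/4$ contributes $O(\lambda^{2+4\sigma})$ to $\fm^2$.
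\end{proof}

\subsection{Pointwise decay}
\begin{proposition}\label{prop:point}
If $\rho(t')\le(t')^{-2+2\theta}$ for all $t'\in[t_0,t]$, then $\fh(t)^2\lesssim t_0^{-1/2000}\,t^{-1}$.
\end{proposition}
\begin{proof}
Here $\lambda=t^{-1+\theta}$. Let $\delta:=t^{-1/200}$.

\textbf{Step 1.} (The region $1-s^2\le\delta$.) Let $\chi$ equal $1$ in this region and be supported in $\{1-s^2\le2\delta\}$, with $|\chi_x|\lesssim(\delta t)^{-1}$. Multiply $cg_{xx}+g+G=e_0$ by $\chi^2g$ and integrate. On the support of $\chi$ we have $c\lesssim\delta$, and $|(\chi^2c)_x|\lesssim1/t$. We obtain $\|\chi g\|^2\lesssim\delta$, and then
\[
\|\chi g_x\|^2\lesssim\|\chi g\|\,\|g_{xx}\|+(\delta t)^{-1}\lesssim\delta^{1/2}t^\theta.
\]
Integrating \eqref{eq:Pix} from infinity, we get $|\Pi|\lesssim t^{-1+2\theta}\delta^{1/4}$. By \eqref{eq:gPi} and $s\dot g=e_1-g_x$,
\begin{equation}\label{eq:outer}
g^2\lesssim t^{-1-1/1000}\ \text{ if }1-s^2\le\delta,\qquad p^2\lesssim t^{-1-1/1000}\ \text{ if }1-s^2=\delta.
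\end{equation}

\textbf{Step 2.} (Energy in thin cones.) Let $P(t,s):=t\,p(t,st)^2$. Fix $s_0$ and $T'\ge t_0$ with $\gamma_{s_0}^2\le(T')^{1/200}$. We consider times $t\in[T',2T']$ and rays with $|s-s_0|\le h:=(T')^{-1/4}$. In this region $|g|+|\dot g|\lesssim\gamma_{s_0}\lambda^{1/2}$, so \eqref{eq:px} and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:slow}
|P(t,s)-P(t,s_0)|\lesssim t^{-1/8+1/200}.
\end{equation}
We use the following non-oscillating versions of the energy density and flux:
\[
\wt e:=\tfrac12\big(\dot g^2+g^2-gg_{xx}\big)+W,\qquad\wt\jmath:=\tfrac12\big(g\dot g_x-\dot gg_x\big).
\]
Equations \eqref{eq:g} and \eqref{eq:e} give
\begin{align*}
\partial_t\wt e+\partial_x\wt\jmath&=\dot g(\dot r-Vg)+r\big(g+G-\tfrac12g_{xx}\big)-\tfrac12gr_{xx}+W_\Phi\Phi_t=O_{L^1}(\lambda^2),\\
\wt\jmath-s\wt e&=\tfrac12(ge_3-\dot ge_1)+O(|g|^3),\\
\wt e&=\tfrac12\gamma_s^2p^2+O\big(\gamma_s^2(|g||e|+|g|^3)\big).
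\end{align*}
Let $\zeta\ge0$ be a bump function on $[-1,1]$ of integral one, and put
\[
I(t):=h^{-1}\int\zeta\Big(\frac{s-s_0}h\Big)\,\wt e\ud x.
\]
The first two relations yield
\[
|I'|\lesssim h^{-2}t^{-1}\big(\lambda+ht\lambda^{3/2}\big)+h^{-1}\lambda^2\lesssim t^{-6/5}.
\]
The third relation and \eqref{eq:slow} yield $I(t)=\frac12\gamma_{s_0}^2P(t,s_0)+O(t^{-1/10})$. Hence $|P(t,s_0)-P(T',s_0)|\lesssim(T')^{-1/10}$.

We sum this bound over dyadic times, starting from $t_s:=\max(t_0,\gamma_s^{400})$. By \eqref{eq:init} or \eqref{eq:outer}, $P(t_s,s)\lesssim t_s^{-1/1000}$. Therefore
\begin{equation}\label{eq:inner}
p^2\lesssim t_0^{-1/2000}\,\gamma_s^{-1/5}\,t^{-1}\qquad\text{if }1-s^2\ge\delta.
\end{equation}

\textbf{Step 3.} (H\"older bound.) Where $1-s^2\ge\delta$, we have $|g|\lesssim p$ and $|g_x|\lesssim\gamma_sp+\lambda$, and we interpolate using \eqref{eq:inner}. Elsewhere, we interpolate between \eqref{eq:outer} and the bound in $H^1\subset C^{1/2}$. This gives $\|g\|_{C^\epsilon}^2\lesssim t_0^{-1/2000}t^{-1}$. The bound for $\dot g$ follows from \eqref{eq:gdot}.
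\end{proof}

\subsection{Normal form}
Both $\bs w=\partial_x\bs g$ and $\bs w=\bs z$ solve an equation of the form
\begin{equation}\label{eq:w}
\partial_t\bs w=\bs A\bs w-(0,G_gw)+\bs f,
\end{equation}
with a localised source $\bs f$. Indeed, differentiating and using \eqref{eq:g}, we find respectively
\begin{align}
\bs f&=\partial_x\bs r-\big(0,(Vg)_x+G_\Phi\Phi_x\big),\notag\\
\bs f&=\bs Z\bs r-\bs Z(0,Vg)-\big(0,\,xrG_g+G_\Phi(t\Phi_x+x\Phi_t)\big).\label{eq:fz}
\end{align}
Let $\|\bs f\|_*:=\|\la d\ra^3|\bs f|_1\|$. In the first case $\|\bs f\|_*\lesssim\fm+\lambda^{3/2}$, and in the second case $\|\bs f\|_*\lesssim t(\fm+\lambda^{3/2})$.

\begin{lemma}\label{lem:nf}
For a solution of \eqref{eq:w} there is a pair $\wt{\bs w}$ such that
\begin{gather*}
\|\wt{\bs w}-\bs w\|\lesssim\fh\|\bs w\|,\qquad\big\|\la d\ra^{-3}|\wt{\bs w}-\bs w|_1\big\|\lesssim\fm\|\bs w\|,\\
\|\partial_t\wt{\bs w}-\bs A\wt{\bs w}-\bs f\|\lesssim\big(\fh^2+\fm+\lambda^{3/2}\big)\|\bs w\|+\fm\|\bs f\|_*.
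\end{gather*}
\end{lemma}
\begin{proof}
For any pair $\bs u$, let $u_\pm:=\frac12(u\mp i\la\partial_x\ra^{-1}\dot u)$, where $\la\partial_x\ra$ has the symbol $\la\xi\ra$. Let $\bs B(\bs u,\bs w)=(B,\dot B)$ be the sum, over signs $\iota_1$ and $\iota_2$, of the bilinear multipliers acting on $(u_{\iota_1},w_{\iota_2})$ with the symbols
\[
b=\frac{-2}{1+2\big(\iota_1\iota_2\la\xi_1\ra\la\xi_2\ra-\xi_1\xi_2\big)},\qquad\dot b=i\big(\iota_1\la\xi_1\ra+\iota_2\la\xi_2\ra\big)b.
\]
They are chosen so that
\[
\bs B(\bs A\bs u,\bs w)+\bs B(\bs u,\bs A\bs w)=\bs A\bs B(\bs u,\bs w)+(0,2uw).
\]

With $\xi_j=\sinh\vartheta_j$, the denominator is $1\pm2\cosh(\vartheta_1\mp\vartheta_2)$. Thus, for $\la\xi_j\ra\simeq\Lambda_j$,
\[
|\partial_{\xi_1}^{j_1}\partial_{\xi_2}^{j_2}b|\lesssim\Lambda_1^{-j_1}\Lambda_2^{-j_2}\,\frac{\min(\Lambda_1,\Lambda_2)}{\max(\Lambda_1,\Lambda_2)}.
\]
The dyadic pieces of $B$, $\partial_xB$ and $\dot B$ are therefore given by convolution kernels whose $L^1$ norms, with any polynomial weight, are $O(\min(\Lambda_1,\Lambda_2))$. Since $\|P_{\Lambda_2}w_\pm\|\lesssim\Lambda_2^{-1}\|\bs w\|$, we get
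\[
\|\bs B(\bs u,\bs w)\|\lesssim\sum_{\Lambda,\pm}\log(2\Lambda)\|P_\Lambda u_\pm\|_{L^\infty}\|\bs w\|\lesssim\fh(\bs u)\|\bs w\|\lesssim\|\bs u\|\|\bs w\|.
\]
Because $\la d(x)\ra\lesssim\la x-x'\ra\la d(x')\ra$, powers of $\la d\ra$ can be moved through these kernels. Hence also
\[
\big\|\la d\ra^{-3}|\bs B(\bs g,\bs w)|_1\big\|\lesssim\fm\|\bs w\|,\qquad\|\bs B(\bs g,\bs f)\|\lesssim\fm\|\bs f\|_*.
\]

Let $\alpha:=\frac12U'''(\Phi)$, so that $G_g=2\alpha g+O(g^2)$, and set $\wt{\bs w}:=\bs w+\alpha\bs B(\bs g,\bs w)$. The first two claims follow. The quadratic term cancels, and $\partial_t\wt{\bs w}-\bs A\wt{\bs w}-\bs f$ is the sum of the following terms.
\begin{itemize}
\item The terms $(0,O(g^2)w)$, $-\alpha\bs B((0,G),\bs w)$ and $-\alpha\bs B(\bs g,(0,G_gw))$. They are $O(\fh^2\|\bs w\|)$.
\item The term $\alpha\bs B(\bs r-(0,Vg),\bs w)$, which is $O((\fm+\lambda^{3/2})\|\bs w\|)$.
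\item The term $\alpha\bs B(\bs g,\bs f)$, which is $O(\fm\|\bs f\|_*)$.
\item Terms in which a derivative falls on $\alpha$. They carry a factor $\varpi$, and so are $O(\fm\|\bs w\|)$.\qedhere
\end{itemize}
\end{proof}

For $\bs w=\partial_x\bs g$, the free energy estimate now gives
\begin{equation}\label{eq:H2}
\frac{\mathrm d}{\mathrm dt}\|\wt{\bs w}\|\lesssim\big(\fh^2+\fm+\lambda^{3/2}\big)\|\wt{\bs w}\|+\fm+\lambda^{3/2},\qquad\|\wt{\bs w}\|\simeq\|\partial_x\bs g\|.
\end{equation}

\subsection{The boost energy}
We first consider one potential $\mathcal V=V_0(\gamma_v(x-a-vt))$ moving at constant speed, and the linear equation
\begin{equation}\label{eq:onewell}
\partial_t\bs g=\bs A\bs g-(0,\mathcal Vg).
\end{equation}
Define
\[
\cH_v(\bs g):=\int\Big(\frac12|\bs g|_1^2+v\dot gg_x\Big)\ud x,\qquad\bs D_v:=\partial_x+v\bs A.
\]
The quantity $\cH_v(\bs g)+\frac12\int\mathcal Vg^2$ is conserved by \eqref{eq:onewell}. So is the same quantity evaluated at $(\partial_t+v\partial_x)\bs g$, which is another solution. From the latter we subtract $1-v^2$ times the former. The identity $(\omega-v\xi)^2-(1-v^2)=(\xi-v\omega)^2$, valid for $\omega^2=1+\xi^2$, shows that the result is $\cH_v(\bs D_v\bs g)+Q(\bs g)$, where
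\[
Q(\bs g):=\int\Big(\frac{\mathcal V}2\big((\dot g+vg_x)^2+(1+v^2+\mathcal V)g^2\big)-\mathcal Vg\big((1+v^2)g_{xx}+2v\dot g_x\big)\Big)\ud x .
\]
Since $\bs A$ commutes with $\bs D_v$ and preserves $\cH_v$, along \eqref{eq:onewell} we have
\begin{equation}\label{eq:Qid}
\frac{\mathrm d}{\mathrm dt}Q(\bs g)=2\cH_v\big(\bs D_v\bs g,\bs D_v(0,\mathcal Vg)\big).
\end{equation}
This is an algebraic identity, valid for every $\bs g\in H^2\times H^1$.

Let $Q_k$ be the form $Q$ with $v=v_k$ and $\mathcal V=V_k$. After one integration by parts, $Q_k$ involves only $g$, $g_x$ and $\dot g$, with exponentially localised coefficients. In particular $|Q_k(\bs g)|\lesssim\fm^2$.

Let $\beta$ be odd and smooth, with $0\le\beta'\le1$, $\beta(s)=s$ for $|s|\le\eta^{1/4}$, and $\beta'(s)=0$ for $|s|\ge2\eta^{1/4}$. Put $b:=\beta(x/t)$. With $\wt{\bs z}$ given by Lemma~\ref{lem:nf}, we define
\[
\cN:=E_b(\wt{\bs z})+t^2\sum_kQ_k(\bs g),\qquad E_b(\bs w):=\int\Big(\frac12|\bs w|_1^2+b\dot ww_x+\frac12b_xw\dot w\Big)\ud x .
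\]

\begin{lemma}\label{lem:coer}
There is $C>0$ such that $\cN+C\simeq\|\bs z\|^2+t^2\fM^2+1$.
\end{lemma}
\begin{proof}
Only the lower bound needs proof. Since $E_b(\wt{\bs z})=(\frac12+O(\eta^{1/4}))\|\bs z\|^2$, we may replace $E_b(\wt{\bs z})$ by $\frac12\|\bs z\|^2$.

Let $I_k:=[a_k-R_0,a_k+R_0]$ with $R_0$ large. These intervals are disjoint if $\eta$ is small. On $I_k$ we have $|\bs z/t-\partial_x\bs g|_1\lesssim\eta^{1/4}|\bs g|_2$. Thus, with $\mathcal V=V_0(x-a_k)$,
\[
\frac1{2t^2}\int_{I_k}|\bs z|_1^2+Q_k(\bs g)=\frac12\int_{I_k}\Big(\dot g_x^2+\mathcal V\dot g^2+g_x^2+\mathcal Vg^2+(g_{xx}-\mathcal Vg)^2\Big)+O(\delta_1\fM^2),
\]
where $\delta_1:=\eee^{-R_0/2}+C(R_0)\eta^{1/4}$. By \eqref{eq:decomp}, the integrals over $I_k$ of $gH'(\cdot-a_k)$ and $\dot gH'(\cdot-a_k)$ are $O(\delta_1\fM)$.

We apply Lemma~\ref{lem:hardy} to $g$ and to $\dot g$. The right hand side above is then at least
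\[
c\Big(\int_{I_k}|\partial_x\bs g|_1^2+p(a_k)^2\Big)-C\delta_1\fM^2,
\]
with $c$ and $C$ independent of $R_0$. Summing over $k$ and adding the integral of $|\bs z|_1^2/(2t^2)$ outside the intervals, we obtain
\[
t^{-2}\Big(\tfrac12\|\bs z\|^2+t^2\sum_kQ_k(\bs g)\Big)\ge c'\Big(t^{-2}\|\bs z\|^2+\sum_kp(a_k)^2\Big)-C\delta_1\fM^2 .
\]
By Lemma~\ref{lem:basic}(i), the last term is absorbed if $R_0$ is large and then $\eta$ is small.
\end{proof}

\begin{proposition}\label{prop:N}
We have
\[
\cN'\le C\big(\eta^{1/2}t^{-1}+\fh^2\big)\|\bs z\|^2+Ct^2\lambda^{2-3\theta}\big(\fm+\lambda^{3/2}\big).
\]
\end{proposition}
\begin{proof}
We call a term negligible if it is $O(t^2\lambda^{2-3\theta}(\fm+\lambda^{3/2}))$. Recall that $\|\bs z\|\le t\lambda$ and $\fm\le\fM\le\lambda$.

\textbf{Step 1.} (The energy of $\wt{\bs z}$.) Along the free flow, using $b_t=-sb_x$ and $b_x\ge0$,
\[
\frac{\mathrm d}{\mathrm dt}E_b(\bs w)=\int\Big({-}b_x\big(w_x^2+s\dot ww_x\big)+\frac12b_{xt}w\dot w+\frac14b_{xxx}w^2\Big)\ud x\le C\eta^{1/2}t^{-1}\|\bs w\|^2
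\]
for $t_0$ large. By Lemma~\ref{lem:nf}, up to negligible terms,
\[
\frac{\mathrm d}{\mathrm dt}E_b(\wt{\bs z})\le C\big(\eta^{1/2}t^{-1}+\fh^2\big)\|\bs z\|^2+2E_b(\bs z,\bs f),
\]
with $\bs f$ given by \eqref{eq:fz}. We examine the terms of $\bs f$.

The last term in \eqref{eq:fz} and the term $\bs Z(0,(V-\sum V_k)g)$ have norms $O(t\lambda\fm)$, so their contributions are negligible. In $E_b(\bs z,\bs Z\bs r)$, we integrate by parts to remove the derivatives $g_{xx}$ and $\dot g_x$. Lemma~\ref{lem:mod} then bounds this term by $Ct^2\lambda^{2-\theta}\fm$.

It remains to consider $\bs Z(0,V_kg)$. By \eqref{eq:B},
\[
|s-v_k|+|b-v_k|+1/t\lesssim\lambda^{1-3\theta}\la x-a_k\ra .
\]
In $E_b(\bs z,\bs Z(0,V_kg))$ we may therefore replace $E_b$ by $\cH_{v_k}$, $\bs Z$ by $t\bs D_{v_k}$, and $\bs z$ by $t\bs D_{v_k}\bs g$. One factor always involves only $g$ and $g_x$, so the error is $O(t^2\lambda^{2-3\theta}\fm)$. Up to negligible terms, we find
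\begin{equation}\label{eq:bad}
2E_b(\bs z,\bs f)=-2t^2\sum_k\cH_{v_k}\big(\bs D_{v_k}\bs g,\bs D_{v_k}(0,V_kg)\big).
\end{equation}

\textbf{Step 2.} (The local forms.) The term $2tQ_k(\bs g)=O(t\fm^2)$ is negligible. The derivative of $Q_k(\bs g)$ differs from the right hand side of \eqref{eq:Qid} by the following terms:
\begin{itemize}
\item $O((|a_k'-v_k|+|v_k'|)\fm^2)$, from the variation of the coefficients;
\item $2Q_k\big(\bs g,\bs r-(0,(V-V_k)g+G)\big)=O(\lambda^{2-\theta}\fm)$, by Lemma~\ref{lem:mod} and \eqref{eq:pq}.
\end{itemize}
After multiplication by $t^2$, both are negligible. The main terms cancel \eqref{eq:bad}.
\end{proof}

\section{Main order asymptotic behaviour}\label{sec:asym}
\subsection{Closing the bootstrap}
\begin{proposition}\label{prop:close}
The decomposition \eqref{eq:decomp} and the bounds \eqref{eq:B} persist as long as $\rho\le\eta$.
\end{proposition}
\begin{proof}
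We assume \eqref{eq:B} on $[t_0,T]$ and improve each bound. To estimate time integrals of $\fm$, we divide the time interval into intervals of length comparable to $\lambda^{-1/2}$ and use Proposition~\ref{prop:local}. On a bounded number of these intervals at each end, we use $\fm\le\lambda$ instead. Let $T_1$ be as in Lemma~\ref{lem:collapse}, with $T_1:=T$ if there is no such time.

\textbf{Step 1.} (Times $t\le T_1$.) Here $\lambda=t^{-1+\theta}$. By \eqref{eq:av}, $|(a_k-tv_k)'|\lesssim t\lambda^2$. Hence
\begin{equation}\label{eq:phase1}
|v_k(t)-v_k(t')|\lesssim t^{-1+2\theta}\quad\text{for }t\le t'\le T_1,\qquad|a_k-tv_k|\lesssim t^{3\theta}.
\end{equation}
This improves the first two bounds in \eqref{eq:B}. Since $\sigma=100\,\theta$, Proposition~\ref{prop:local} gives
\[
\int_{t_0}^{t}\big(\fm+\lambda^{3/2}\big)\lesssim1,\qquad\int_{t_0}^{t}(t')^2\lambda^{2-3\theta}\big(\fm+\lambda^{3/2}\big)\ud t'\lesssim1.
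\]
By Proposition~\ref{prop:point}, the coefficient $C(\eta^{1/2}t^{-1}+\fh^2)$ is an arbitrarily small multiple of $1/t$. We apply Gronwall's inequality to \eqref{eq:H2} and to Proposition~\ref{prop:N}. With Lemma~\ref{lem:coer}, we obtain
\[
\|\bs z\|^2+t^2\fM^2+\|\partial_x\bs g\|^2\lesssim t^{\theta/10}.
\]
Since $t\lambda^{1+\theta/2}\ge t^{\theta/2}$, this improves the last two bounds in \eqref{eq:B}.

\textbf{Step 2.} (Times $t\ge T_1$.) We use Lemma~\ref{lem:collapse}. It gives $t\simeq T_1$, $\lambda\gtrsim T_1^{-1+\theta}$ and $\int_{T_1}^t\lambda^2\lesssim\lambda(t)$. Hence
\[
|v_k|\lesssim\eta^{1/2},\qquad|v_k-a_k/t|\lesssim T_1^{-1+3\theta}+\lambda\ll\lambda^{1-3\theta}.
\]
By Lemma~\ref{lem:basic}(ii), $\fh^2+\fm+1/t\lesssim\lambda^{1+\theta/3}$, and the integral of this quantity over $[T_1,t]$ is bounded. Gronwall's inequality and Proposition~\ref{prop:local} now give $\|\partial_x\bs g\|^2\lesssim t^{\theta/10}$ and
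\[
t^{-2}\|\bs z\|^2+\fM^2\lesssim T_1^{-2+\theta/10}+\lambda^{2+\sigma/2}\ll\lambda^{2+\theta}.
\]

\textbf{Step 3.} (The energy norm.) Expanding the conserved energy and using \eqref{eq:pq}, we find
\begin{equation}\label{eq:energy}
E(\bs\phi)=M\sum_k\gamma_k+\frac12\|\bs g\|^2+O\big(\lambda^{2-\theta}+|\vec v|\,\fm+\|g\|_{L^\infty}\|\bs g\|^2\big).
\end{equation}
Since $E(\bs\phi)\le nM+O(1/t_0)$, we get $\|\bs g\|^2\lesssim\eta^{5/6}$. This improves the remaining bound.
\end{proof}

\subsection{Analysis of the $n$-body problem}
\begin{proof}[Proof of Theorem~\ref{thm:1}]
If $\rho$ reaches $t^{-2+2\theta}$, then Proposition~\ref{prop:close} and Lemma~\ref{lem:collapse} show that it reaches $\eta$ in finite time. This is alternative (i).

Otherwise, \eqref{eq:B} holds for all $t\ge t_0$, with $\lambda=t^{-1+\theta}$. By \eqref{eq:phase1},
\[
v_k=w_k+O(t^{-1+2\theta}),\qquad a_k=w_kt+O(t^{3\theta}),
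\]
so $w_1\le\dots\le w_n$. Propositions~\ref{prop:point} and~\ref{prop:local} give \eqref{eq:thm-rad}, and \eqref{eq:energy} gives \eqref{eq:thm-en}. The error in \eqref{eq:force} satisfies
\begin{equation}\label{eq:err}
\int_t^\infty\big(\lambda^{5/2}+\fm^2\big)\lesssim t^{-1-\sigma}.
\end{equation}

Fix a maximal group of $\nu$ kinks with asymptotic velocity $w$, and relabel it so that $i=0$. From now on, constants may depend on the solution. The interactions with the other groups decay exponentially. Summing \eqref{eq:force} over the group, we see that its momentum $M\sum\gamma_kv_k$ equals $\nu M\Gamma w+O(t^{-1-\sigma})$. Hence
\begin{equation}\label{eq:centre}
\sum_{k=1}^\nu(v_k-w)=O(t^{-1-\sigma}).
\end{equation}
Together with \eqref{eq:av}, this proves the claim about the centre of the group. It also completes the proof if $\nu=1$.

Let $\nu\ge2$, and let $\vec y$ and $\vec q$ now have the components $1\le k<\nu$. By \eqref{eq:force} and \eqref{eq:yq},
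\[
\vec y\,'=\vec q+O(t^{-2+5\theta}),\qquad\vec q\,'=-\frac{2\kappa^2}{M\Gamma^2}\,\Delta\eee^{-\vec y}+O(\lambda^{5/2}+\fm^2).
\]
Put $\varsigma_k:=k(\nu-k)/2$, so that $\Delta\vec\varsigma=(1,\dots,1)$. We introduce the time $s:=\log t$ and the unknowns
\[
Y_k:=y_k-2\log\frac{\kappa t}\Gamma+\log(M\varsigma_k),\qquad X_k:=tq_k-2.
\]
Then $|\vec Y|+|\vec X|\lesssim\eee^{3\theta s}$. With componentwise products, the system becomes
\begin{equation}\label{eq:XY}
\frac{\mathrm d\vec Y}{\mathrm ds}=\vec X+O(\eee^{-s/2}),\qquad\frac{\mathrm d\vec X}{\mathrm ds}=\vec X+2\Delta\big(\vec\varsigma\,(1-\eee^{-\vec Y})\big)+\vec\varrho,
\end{equation}
where $\int_s^{s+1}|\vec\varrho\,|\lesssim\eee^{-\sigma s}$ by \eqref{eq:err}. Let
\[
F:=\vec Y\cdot\Delta^{-1}\vec X,\qquad K:=\vec X\cdot\Delta^{-1}\vec X+2\sum_k\varsigma_kY_k(1-\eee^{-Y_k})\ge0.
\]
We obtain
\[
\frac{\mathrm dF}{\mathrm ds}=F+K+\varrho_1,\qquad\frac12\frac{\mathrm d}{\mathrm ds}\big(\vec Y\cdot\Delta^{-1}\vec Y\big)=F+\varrho_2,
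\]
where $\varrho_1$ and $\varrho_2$ are integrable in $s$. Since $F=o(\eee^s)$, the first equation gives
\[
F(s)=-\int_s^\infty\eee^{s-s'}(K+\varrho_1)\ud s'.
\]
As $\vec Y\cdot\Delta^{-1}\vec Y\ge0$, the second equation shows that $\int^SF\ud s$ is bounded below as $S\to\infty$. By Fubini's theorem, $K$ is integrable. Then $F$ is integrable, so $\vec Y\cdot\Delta^{-1}\vec Y$ converges. Its limit is zero, because $K\gtrsim\min(|\vec Y|,|\vec Y|^2)$. Thus $\vec Y\to0$, which is \eqref{eq:law}.

Integrating the second equation in \eqref{eq:XY} from infinity gives $\vec X\to0$. Together with \eqref{eq:centre}, this is \eqref{eq:lawv}.
\end{proof}

\section{Existence for prescribed positions and radiation}\label{sec:exist}
\begin{proof}[Proof of Theorem~\ref{thm:2}]
We keep the translated time. Let $\mathcal B$ be the open cube $\max_k|v_{0,k}|<t_0^{-1+3\theta}$, whose closure is the set \eqref{eq:datav}. Define a target trajectory by
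\[
\bar a_k(T):=a_{0,k}+w_k(T-t_0)+(2k-n-1)\log(T/t_0).
\]
Let $\mathcal O$ be the set of $(T,\vec v_0)\in[t_0+1,\infty)\times\mathcal B$ such that $\rho(t)<t^{-2+2\theta}$ on $[t_0,T]$. By continuity of the flow, $\mathcal O$ is relatively open, and the map
\[
\Theta(T,\vec v_0):=\Big(\frac{a_k(T)-\bar a_k(T)}{T-t_0}\Big)_{k=1}^n
\]
is continuous on it. By \eqref{eq:av} and \eqref{eq:phase1},
\begin{equation}\label{eq:Theta}
\Theta(T,\vec v_0)=\vec v_0+O(t_0^{-1+2\theta}).
\end{equation}
The slice of $\mathcal O$ at $T=t_0+1$ is all of $\mathcal B$. By \eqref{eq:Theta}, the Brouwer degree of $\Theta(t_0+1,\cdot)$ at $0$ equals one.

We claim that the zeros of $\Theta$ with $T$ bounded form a compact subset of $\mathcal O$. Let $(T,\vec v_0)$ be a limit of zeros. By \eqref{eq:Theta}, $\vec v_0\in\mathcal B$. By continuity, $\rho(t)\le t^{-2+2\theta}$ on $[t_0,T]$, and $a_k(T)=\bar a_k(T)$ for all $k$. Since the $w_k$ are non-decreasing, the last equality gives $\rho(T)\lesssim t_0^{-1}T^{-2}$. By Lemma~\ref{lem:collapse}, $\rho$ cannot then have reached $t^{-2+2\theta}$ on $[t_0,T]$. This proves the claim.

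The homotopy invariance of the degree, in its version with varying domains \cite[Theorem 3.1]{Dei}, now gives a zero $(T,\vec v_0^{\,T})\in\mathcal O$ for every $T\ge2t_0$. For the corresponding solution, the mean of $a_k'$ over $[t_0,T]$ equals $w_k+O(T^{-1}\log T)$. By \eqref{eq:av} and \eqref{eq:phase1}, it also equals $v_k(T)+O(T^{-1+2\theta})$. Using \eqref{eq:phase1} once more, we obtain
\[
|v_k(t)-w_k|\lesssim t^{-1+2\theta},\qquad\rho(t)\le t^{-2+2\theta}\qquad\text{for all }t\in[t_0,T],
\]
uniformly in $T$.

Let $\vec v_0$ be a limit point of $\vec v_0^{\,T}$ as $T\to\infty$. By continuity of the flow, the solution with initial velocities $\vec v_0$ satisfies both bounds for all $t\ge t_0$. It therefore falls under alternative (ii) of Theorem~\ref{thm:1}, with the asymptotic velocities $w_1,\dots,w_n$.
\end{proof}

\end{document}
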